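\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\title[Recognising AF algebras by their $K$-theory]{On Recognising AF Algebras and AF Higher Rank Graph $C^*$-Algebras by their $K$-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Oinf}{\mathcal{O}_\infty}
\newcommand{\eps}{\varepsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\id}{id}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{lemma}[thrm]{Lemma}
\newtheorem{cor}[thrm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
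\newtheorem{rem}[thrm]{Remarks}
\newtheorem{exs}[thrm]{Examples}

\begin{document}

\begin{abstract}
We prove that a separable $C^*$-algebra is AF if and only if it is nuclear, has real rank zero and stable rank one, has trivial $K_1$-group and unperforated $K_0$-group, and all of its ideals satisfy the UCT. We do not assume simplicity, quasidiagonality, $\mathcal Z$-stability or any inductive limit decomposition. This gives an abstract characterisation of the AF algebras, as asked for by Effros. For the $C^*$-algebra of a row-finite $k$-graph with no sources, nuclearity and the UCT can be omitted from the list. We thereby obtain, for every $k$, a $K$-theoretic answer to the question of Evans and Sims of when such an algebra is AF.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{KP00} Kumjian and Pask associated a $C^*$-algebra $C^*(\Lambda)$ to each row-finite $k$-graph $\Lambda$ with no sources, and showed that it is stably isomorphic to the crossed product of an AF algebra by $\Z^k$. Evans \cite{Ev08} used this description to obtain a spectral sequence for $K_*(C^*(\Lambda))$ from the vertex matrices of $\Lambda$. His aim was to identify these algebras through their $K$-theory, and the Kirchberg--Phillips theorem achieves this when they are simple and purely infinite.

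Among the stably finite algebras, the first that one would like to identify are the AF algebras. The algebra of a $1$-graph is AF exactly when the graph has no cycles \cite{KPR98}. Evans and Sims \cite{ES12} asked when the algebra of a $k$-graph is AF. They answered the question for graphs with finitely many vertices, and showed that the natural analogue of having no cycles is necessary but in general not sufficient.

Behind this difficulty lies an older one. AF algebras are classified by their ordered $K_0$-groups \cite{El76}, but this is of no help until one knows that a given algebra is AF, and Effros \cite{Ef82} asked for an abstract characterisation of the class. For \emph{simple} algebras one is now available. It combines the classification of simple nuclear $\mathcal Z$-stable algebras satisfying the Universal Coefficient Theorem (UCT), for which see \cite{Lin04,TWW17,CGSTW}, with the recent theorem that strict comparison implies $\mathcal Z$-stability \cite{OA1,OA2}. The results known to us without simplicity either start from an inductive limit of homogeneous algebras, as in \cite{El93,DG97}, or restrict the ideal lattice so that one can reduce to simple subquotients, for instance by Brown's extension theorem \cite{Br82}. A $k$-graph algebra comes with no such limit decomposition, and it need not have any simple subquotient.

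Our main result, Theorem \ref{T:Main}, places no restriction on the ideal lattice:
\begin{quote}
\emph{A separable $C^*$-algebra $A$ is AF if and only if it is nuclear, it has real rank zero and stable rank one, $K_1(A)=0$, $K_0(A)$ is unperforated, and every ideal of $A$ satisfies the UCT.}
\end{quote}
For $k$-graph algebras the first and last conditions can be dropped (Theorem \ref{T:kgraph}).

The plan of the proof is modelled on Schafhauser's \cite{Sch20}: first approximate in trace, and then use $KK$-theory to remove an error that is invisible to traces. Three changes are needed.

First, we obtain the tracial approximation directly, by a tiling argument that treats all traces at once and allows finite-dimensional representations. It adapts Popa's local approximation technique \cite{Po97} and the exhaustion argument of Connes, Feldman and Weiss \cite{CFW81}. For simple algebras it is closely related to the theorem of \cite{OA2} on uniform property $\Gamma$, although we do not use \cite{OA1,OA2}.

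Second, the tracial states of a non-simple algebra may miss most of it. We therefore replace the trace-kernel ideal by a smaller algebra, defined by the traces of all corners simultaneously.

Third, we extract the $KK$-theoretic information that we need from Kirchberg's classification of non-simple $\Oinf$-stable algebras \cite{Ki00,Ga24}, by means of Pimsner's pair of Fock representations \cite{Pi97}. This yields a stable form of the theorem. The stabilisation is then removed by an absorption argument, in which pure states are excised as in the work of Matui and Sato \cite{MS12}.

The paper is arranged as follows. In \S\ref{S:Prelim} we collect the facts about real rank zero and ideal-related $KK$-theory that we shall quote. In \S\ref{S:Tiling} we prove the tiling theorem. In \S\ref{S:Dense} we use it to construct an AF subalgebra which has the same $K$-theory as the given algebra and is dense for every trace. In \S\ref{S:Main} we show that every finite set can be conjugated almost into this subalgebra, which proves the main theorem. Finally, \S\ref{S:Applications} contains the applications to higher rank graphs, some further consequences, and examples concerning the hypotheses.

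\section{Preliminaries}\label{S:Prelim}

Ideals are closed and two-sided, subalgebras are $C^*$-subalgebras, and $\otimes$ is the minimal tensor product. We write $x\approx_\eps y$ for $\|x-y\|<\eps$. The bounded and compact operators on a Hilbert space $H$ are denoted by $\B(H)$ and $\K(H)$.

For a $C^*$-algebra $A$ we put $A_\infty:=\ell^\infty(\N,A)/c_0(\N,A)$, and we regard $A$ as the subalgebra of constant sequences. If $A$ is unital then $T(A)$ is its set of tracial states, and $\|x\|_{2,\tau}:=\tau(x^*x)^{1/2}$. The Murray--von Neumann monoid is denoted by $V(A)$, and its image is the positive cone of $K_0(A)$. The group $K_0(A)$ is \emph{unperforated} if $nx\ge0$ implies $x\ge 0$ for all $n\ge1$.

By the UCT we mean that of Rosenberg and Schochet \cite{RS87}. A $*$-homomorphism between separable algebras satisfying the UCT is a $KK$-equivalence if it induces an isomorphism in $K$-theory.

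\begin{rem}\label{R:RR0}
Let $A$ have real rank zero. We use the following standard facts; see \cite{BP91,Zh90} and \cite[\S6.5]{Bl98}.
\begin{enumerate}
\item Hereditary subalgebras, quotients and matrix algebras of $A$ have real rank zero, and so does $A_\infty$. The algebra $A$ has an approximate unit of projections, and projections lift from quotients. Ideals are generated by their projections and correspond to the order ideals of $V(A)$. The monoid $V(A)$ has the Riesz decomposition property, and it is cancellative if and only if $A$ has stable rank one.
\item Let $D$ be a finite-dimensional unital subalgebra of the multiplier algebra of $A$, with matrix units $d^l_{ij}$. Then $A$ has an approximate unit of projections commuting with $D$. Indeed, take $\sum_{l,i}d^l_{i1}t_ld^l_{1i}$, where $t_l$ runs through an approximate unit of projections for $d^l_{11}Ad^l_{11}$.
\item (Excision, cf. \cite{AAP86}.) Let $A$ be unital, $\phi$ a pure state, $F\subset A$ finite and $\delta>0$. Then there is a projection $e$ with $\phi(e)=1$ and $eae\approx_\delta\phi(a)e$ for all $a\in F$. Indeed, $\ker\phi=L+L^*$, where $L$ is the left kernel of $\phi$, and we may take $1-e$ from an approximate unit of projections for $L\cap L^*$.
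\end{enumerate}
\end{rem}

\begin{defn}
A $C^*$-algebra $A$ is {\bf of AF type} if it is separable and nuclear, has real rank zero and stable rank one, $K_1(A)=0$, and $K_0(A)$ is unperforated.
\end{defn}

\begin{lemma}\label{L:type}
Let $A$ be of AF type.
\begin{enumerate}
\item Every ideal of $A$, and every corner $eAe$ by a projection, is of AF type.
\item If $e$ is a non-zero projection then $T(eAe)\ne\emptyset$. If $p\le e$ is a projection with $\tau(p)<1/2$ for all $\tau\in T(eAe)$, then $p\precsim e-p$.
\item Let $A$ be unital, let $D$ be a finite-dimensional unital subalgebra and let $x\in K_0(A)^+$. There is a finite-dimensional subalgebra $D'\supseteq D$ such that $x$ is in the image of $K_0(D')^+$, and $K_0(D)\to K_0(D')$ has the same kernel as $K_0(D)\to K_0(A)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $I$ be an ideal. As projections lift, $K_0(A)\to K_0(A/I)$ is surjective, so $K_1(I)$ embeds in $K_1(A)=0$. Since $V(I)$ is an order ideal of the cancellative monoid $V(A)$, the map $K_0(I)\to K_0(A)$ is an order embedding. The other conditions pass to hereditary subalgebras, and a corner is stably isomorphic to an ideal.

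(2) The unperforated group $K_0(eAe)$ has $[e]$ as an order unit. It therefore has a state, and an element on which all states are strictly positive is positive \cite{EHS80}. Since $eAe$ is exact, all of these states come from tracial states \cite{BR92,Ha14}. Hence $[e]-2[p]\ge0$, and cancellation gives the claim.

(3) By \cite{EHS80}, $(K_0(A),[1])$ is the limit of a sequence $(K_0(F_j),[1])$ with each $F_j$ finite-dimensional. For large $j$ the map $K_0(D)\to K_0(A)$ factors through a positive unital map $K_0(D)\to K_0(F_j)$ with the same kernel, and $x$ comes from $K_0(F_j)^+$. By cancellation, these maps of $K_0$-groups are induced by unital $*$-homomorphisms $D\to F_j\to A$, and the composite is unitarily equivalent to the inclusion. Take for $D'$ the corresponding conjugate of the image of $F_j$.
\end{proof}

Next we state the results from ideal-related $KK$-theory that we need. Let $A_1$ and $A_2$ be separable nuclear $C^*$-algebras whose primitive ideal spaces are both identified with a space $X$. Write $A_i(U)$ for the ideal corresponding to an open set $U\subseteq X$. A $*$-homomorphism $\phi:A_1\to A_2$ is \emph{$X$-full} if $\phi(A_1(U))$ generates the ideal $A_2(U)$ for every $U$. Such a map has a class in Kirchberg's group $KK(X;A_1,A_2)$.

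\begin{thrm}\label{T:quoted}
Let $A_1$, $A_2$ and $X$ be as above.
\begin{enumerate}
\item {\rm(Dadarlat--Meyer, Gabe.)} If an $X$-full $*$-homomorphism restricts to a $KK$-equivalence $A_1(U)\to A_2(U)$ for every open $U$, then its class in $KK(X;A_1,A_2)$ is invertible.
\item {\rm(Kirchberg, Gabe.)} Suppose that $A_1$ and $A_2$ are unital and $\Oinf$-stable. Every invertible element of $KK(X;A_1,A_2)$ that takes $[1]$ to $[1]$ in $K_0$ is the class of an $X$-full isomorphism. Two unital $X$-full $*$-homomorphisms $A_1\to A_2$ with the same class are asymptotically unitarily equivalent.
\end{enumerate}
\end{thrm}

Part (1) is proved for ideal-related $E$-theory in \cite[Theorem 3.10]{DM12}, and by \cite{Ga22} that theory agrees with $KK(X)$ for the algebras considered here. Part (2) is due to Kirchberg \cite{Ki00}, and is proved in \cite{Ga24}.

\section{Tracial approximation by finite-dimensional subalgebras}\label{S:Tiling}

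In this section $A$ is any unital separable nuclear $C^*$-algebra of real rank zero. We fix a finite set $F\subset A$ of self-adjoint contractions, and projections $f_1,\dots,f_m\in A$ with sum $1$. Projections denoted by $q$, $q'$ or $q_k$ are assumed to commute with every $f_l$.

\begin{defn}
A {\bf frame} of length $n$ is a row $v=(v_1,\dots,v_n)$ in $A$ such that $v_i^*v_j=\delta_{ij}e$ for some projection $e$, possibly zero, and each $v_i$ lies in $f_{l(i)}A$ for some $l(i)$. We put
\[p_v:=\sum_iv_iv_i^*,\qquad M_v:=\spn\{v_iv_j^*\}.\]
A frame $v$ is an {\bf $\eps$-tile in $q$} if $p_v\le q$ and for each $a\in F$ there is a contraction $\alpha\in M_n(\C)$ with
\begin{equation}\label{E:tile}
\sum_{j}\Big\|qav_j-\sum_i\alpha_{ij}v_i\Big\|^2<\eps^2n .
\end{equation}
\end{defn}

The projection $p_v$ commutes with each $f_l$, and $f_lp_v\in M_v$. Condition \eqref{E:tile} is a condition on operator norms, so it gives an estimate for all traces at once. Namely, if $d:=\sum_{i,j}\alpha_{ij}v_iv_j^*\in M_v$ and $r:=qap_v-d$, then $rv_j=qav_j-\sum_i\alpha_{ij}v_i\in Ae$. Hence for every $\tau\in T(A)$,
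\begin{equation}\label{E:tiletrace}
\|r\|_{2,\tau}^2=\sum_j\|rv_j\|_{2,\tau}^2\le\eps^2n\,\tau(e)=\eps^2\tau(p_v).
\end{equation}

We shall produce frames by \emph{orthonormalisation}. Let $y$ be a row with $y_i\in qf_{l(i)}Ae$, such that $y^*y$ is within $\eta<1$ of the unit of $M_n(eAe)$. Then $v:=y(y^*y)^{-1/2}$ is a frame with $p_v\le q$ and $\|v-y\|\le\eta$. Its entries still lie in $f_{l(i)}A$, because $y_i^*y_j=0$ when $l(i)\ne l(j)$.

The first lemma allows a tile to be used after the projection containing it has shrunk.

\begin{lemma}\label{L:shrink}
For all $n\ge 1$ and $\eps>0$ there is $\delta>0$ with the following property. Let $v$ be an $\eps$-tile of length $n$ in $q'$, and let $q\le q'$. Then there is a $2\eps$-tile $w$ in $q$ such that $p_w\xi_1\ne0$ whenever $\xi,\xi_1,\dots,\xi_n$ are unit vectors in a representation of $A$ with $q\xi_i=\xi_i$ and $\|v_i\xi-\xi_i\|<\delta$ for all $i$.
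\end{lemma}

\begin{proof}
Let $0<\delta<1$. We write $o(1)$ for quantities that tend to zero with $\delta$ at a rate depending only on $n$. Put $e:=v_1^*v_1$ and $b:=\sum_iv_i^*(1-q)v_i\in eAe$. Choose a positive $b'\in eAe$ with finite spectrum and $b'\approx_{\delta^2}b$, and let $e'\le e$ be its spectral projection for $[0,\delta]$.

Then $\|(1-q)v_ie'\|^2\le\|e'be'\|<2\delta$. So for small $\delta$ we can orthonormalise $(qv_ie')_i$, and we obtain a frame $w$ with $p_w\le q$ and $\|w_i-v_ie'\|=o(1)$. For $a\in F$ and $\alpha$ as in the definition of the tile $v$,
\[\Big\|qaw_j-\sum_i\alpha_{ij}w_i\Big\|\le\Big\|q\Big(q'av_j-\sum_i\alpha_{ij}v_i\Big)e'\Big\|+o(1).\]
Thus $w$ is a $2\eps$-tile in $q$ if $\delta$ is small.

For vectors as in the statement we have $\langle b\xi,\xi\rangle<n\delta^2$. Therefore $\|(e-e')\xi\|^2\le\delta^{-1}\langle b'\xi,\xi\rangle<(n+1)\delta$. It follows that $\|w_1\xi-\xi_1\|=o(1)$, and so $p_w\xi_1\neq0$ if $\delta$ is small.
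\end{proof}

The second lemma finds tiles wherever some trace remains. It is here that nuclearity is used.

\begin{lemma}\label{L:Folner}
Let $\eps>0$ and let $q_0\ge q_1\ge\cdots$ be projections in $A$ with $\inf_k\tau(q_k)>0$ for some $\tau\in T(A)$. Then there are an index $k$, an irreducible representation of $A$, and unit vectors $\xi_1,\dots,\xi_n$ in it fixed by all of $q_0,q_1,\dots$, with the following property. For every $\delta>0$ there is an $\eps$-tile $v$ of length $n$ in $q_k$ with $\|v_i\xi_1-\xi_i\|<\delta$ for all $i$.
\end{lemma}

\begin{proof}
Let $q:=\inf_kq_k\in A^{**}$ and $\mathcal N:=C^*(A,q)\subseteq A^{**}$. Let $\mathcal M:=\prod_\sigma\B(H_\sigma)$, where $\sigma$ runs over the classes of irreducible representations of $A$.

We claim that the natural map $\mathcal N\to\mathcal M$ is isometric. If $x$ is a $*$-polynomial in $q$ and elements of $A$, then $x^*x$ is the strong limit of a bounded sequence in $A$, obtained by replacing $q$ with $q_k$. By Choquet's theorem each state $\psi$ of $A$ is the barycentre of a probability measure $\mu$ on the pure states. Dominated convergence gives $\psi(x^*x)=\int\phi(x^*x)\,d\mu(\phi)$. So $\|x\|^2$ is the supremum of $\phi(x^*x)$ over the pure states $\phi$, which proves the claim.

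We may thus regard $\mathcal N$ as a subalgebra of $\mathcal M$. Since $A$ is nuclear, $\pi_\tau(A)''$ is injective. So the $*$-homomorphism $\mathcal N\to\pi_\tau(A)''$ extends to a unital completely positive map on $\mathcal M$, which has $\mathcal N$ in its multiplicative domain. Composing with $\tau$ and using $\tau(q)>0$, we obtain a state on $q\mathcal Mq$ that is invariant under conjugation by the unitaries of $q\mathcal Nq$.

We now apply Connes' F\o lner argument \cite{Co76}. For $a\in F$ choose a unitary $u_a\in q\mathcal Nq$ with real part $qaq$. Let $\eta>0$. By Day's convexity argument there is a positive finite-rank $\varrho\in q\mathcal Mq$ with $\Tr\varrho=1$ and $\|u\varrho u^*-\varrho\|_1<\eta$, where $u$ is any $u_a$ or any member of the finite group $\{\sum_l\pm f_lq\}$. After averaging over this group, $\varrho$ commutes with each $f_l$ and the estimate holds with $3\eta$.

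Let $P_t$ be the spectral projection of $\varrho$ for $(t,\infty)$. The Powers--St\o rmer inequality and \cite[Lemma 1.2.6]{Co76} give
\[\int_0^\infty\|[u_a,P_t]\|_{\HS}^2\,dt\le2\sqrt{3\eta},\qquad\text{while}\qquad\int_0^\infty\Tr P_t\,dt=1.\]
If $\eta$ is small then $P=P_t$ satisfies $\sum_{a}\|[u_a,P]\|^2_{\HS}<\eps^2\Tr P$ for some $t$. Both sides are additive over the representations $\sigma$, so we may replace $P$ by its component in a single $\B(H_\sigma)$.

Choose an orthonormal basis $\xi_1,\dots,\xi_n$ for the range of $P$ with $\xi_i\in f_{l(i)}H_\sigma$. These vectors are fixed by $q$. For $a\in F$ put $\alpha_{ij}:=\langle a\xi_j,\xi_i\rangle$. Then
\[\lim_{k\to\infty}\sum_j\Big\|q_ka\xi_j-\sum_i\alpha_{ij}\xi_i\Big\|^2=\|(q-P)aP\|_{\HS}^2<\eps^2n.\]
Fix $k$ such that the sum on the left is less than $\eps^2n$ for all $a\in F$.

By Kadison's transitivity theorem there are $x_i\in q_kf_{l(i)}A$ with $x_i\xi_1=\xi_i$. Put $z_{a,j}:=q_kax_j-\sum_i\alpha_{ij}x_i$. We apply Remarks \ref{R:RR0}(3) to the vector state of $\xi_1$ and the elements $x_i^*x_j$ and $z_{a,j}^*z_{a,j}$. This gives a projection $e$ with $e\xi_1=\xi_1$, such that $ex_i^*x_je$ is as close as we please to $\delta_{ij}e$, and $\|z_{a,j}e\|$ is as close as we please to $\|z_{a,j}\xi_1\|$. The orthonormalisation of $(x_ie)_i$ is then the required tile.
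\end{proof}

\begin{thrm}\label{T:tiling}
Let $A$ be a unital separable nuclear $C^*$-algebra of real rank zero. Let $D_0$ be a finite-dimensional unital subalgebra, $F\subset A$ a finite set and $\eps>0$. Then there are a finite-dimensional subalgebra $D\supseteq D_0$ and elements $d_a\in D$ such that $\|a-d_a\|_{2,\tau}\le3\eps$ for all $a\in F$ and all $\tau\in T(A)$.
\end{thrm}

\begin{proof}
We may assume that $F$ consists of self-adjoint contractions. Suppose first that $D_0$ is commutative, with minimal projections $f_1,\dots,f_m$.

We construct projections $1=q_0\ge q_1\ge\cdots$ recursively. Once $q_k$ has been defined, we choose a countable norm-dense subset $\mathcal T_k$ of the set of $\eps$-tiles in $q_k$. Using an enumeration of $\N\times\N$, we assign to each step $k'$ a member of $\mathcal T_k$ for some $k\le k'$, in such a way that every member of every $\mathcal T_k$ is assigned to some step. At step $k'$ we apply Lemma \ref{L:shrink} to the assigned tile and to $q_{k'}\le q_k$. This gives a $2\eps$-tile $w^{k'}$ in $q_{k'}$, and we put $p_{k'}:=p_{w^{k'}}$ and $q_{k'+1}:=q_{k'}-p_{k'}$.

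We claim that $\tau(q_k)\to0$ for every $\tau\in T(A)$. If not, let $k$ and $\xi_1,\dots,\xi_n$ be as in Lemma \ref{L:Folner}, and let $\delta$ be given by Lemma \ref{L:shrink} for $n$ and $\eps$. By density some $v\in\mathcal T_k$ of length $n$ satisfies $\|v_i\xi_1-\xi_i\|<\delta$ for all $i$. If $v$ is assigned to step $k'$ then $p_{k'}\xi_1\ne0$. This is impossible, because $\xi_1$ is fixed by $q_{k'+1}$.

By Dini's theorem there is therefore $N$ with $\tau(q_N)\le\eps^2$ for all $\tau\in T(A)$. Put
\[D:=q_ND_0\oplus\bigoplus_{k<N}M_{w^k},\]
which contains $D_0$. Let $a\in F$. By \eqref{E:tiletrace} there are $d_k\in M_{w^k}$ such that $r_k:=q_kap_k-d_k$ satisfies $\|r_k\|^2_{2,\tau}\le4\eps^2\tau(p_k)$ for all $\tau$. Since $a=a^*$ and $q_{k+1}ap_k=q_{k+1}r_k$, we have
\[a-\sum_{k<N}d_k=q_Naq_N+\sum_{k<N}(r_k+r_k^*q_{k+1}).\]
The terms on the right lie in $q_NAq_N$, $q_kAp_k$ and $p_kAq_{k+1}$, so they are mutually orthogonal in $L^2(A,\tau)$. Hence the square of the $2$-norm of the sum is at most $\eps^2+8\eps^2$, as required.

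In general let $d^l_{ij}$ be matrix units for $D_0$, and put $e:=\sum_ld^l_{11}$. Apply the commutative case, with a smaller $\eps$, to $eD_0e\subseteq eAe$ and the elements $d^l_{1i}ad^{l'}_{j1}$. If $D'$ is the resulting subalgebra of $eAe$, then $D:=\spn D_0D'D_0$ is a finite-dimensional subalgebra with the required properties.
\end{proof}

\section{A tracially dense AF subalgebra}\label{S:Dense}

In this section $A$ is a non-zero unital $C^*$-algebra of AF type. For a non-zero projection $e\in A$ we let $I_e$ be the ideal that it generates, and we define a seminorm on $A$ by
\[\|x\|_e:=\sup\{\tau(ex^*xe)^{1/2}\;|\;\tau\in T(eAe)\}.\]
Clearly $\|x\|_e\le\|x\|$ and $\|yx\|_e\le\|y\|\,\|x\|_e$.

\begin{lemma}\label{L:seminorm}
Let $e\in A$ be a non-zero projection.
\begin{enumerate}
\item If $e$ is the sum of orthogonal non-zero projections $e_j$, then $\|x\|_e\le\max_j\|x\|_{e_j}$.
\item If $e'\in I_e$ is a non-zero projection then there is $N$ such that $\|xb\|_e\le N\|b\|\,\|x\|_{e'}$ for all $x\in A$ and $b\in e'Ae$.
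\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau\in T(eAe)$. For (1), note that
\[\tau(ex^*xe)=\sum_j\tau(e_jx^*xe_j)\le\sum_j\tau(e_j)\|x\|_{e_j}^2.\]
For (2), choose $N$ with $[e']\le N[e]$. The extension of $\tau$ to a densely finite trace on $I_e$ satisfies $\tau(e')\le N$. Hence $\tau(b^*x^*xb)\le\|b\|^2\tau(e'x^*xe')\le N\|b\|^2\|x\|^2_{e'}$.
\end{proof}

\begin{prop}\label{P:C}
There are finite-dimensional unital subalgebras $D_1\subseteq D_2\subseteq\cdots$ of $A$, and maximal abelian subalgebras $\Delta_k\subseteq D_k$ with $\Delta_k\subseteq\Delta_{k+1}$, having the following properties. Here $C:=\overline{\bigcup_kD_k}$, and $\E$ is the set of non-zero projections in $\bigcup_k\Delta_k$.
\begin{enumerate}
\item The inclusion induces an order isomorphism $K_0(C)\to K_0(A)$.
\item For each $e\in\E$ the ideal $I_e$ has an increasing approximate unit in $\E$.
\item For each $e\in\E$, each self-adjoint contraction $a\in eAe$ and each $\eps>0$, there is a self-adjoint contraction $c\in eCe$ with $\|a-c\|_e<\eps$.
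\end{enumerate}
\end{prop}

\begin{proof}
By separability, each of the three properties amounts to countably many requirements, those for $e$ arising at the stage at which $e$ appears. A requirement that has been met remains met. So it suffices to show that any single requirement can be met by enlarging $D_k$; we then extend $\Delta_k$ to a maximal abelian subalgebra of $D_{k+1}$. For (1) this is Lemma \ref{L:type}(3).

For (2), let $b\in I_e$ and $\eps>0$. By Remarks \ref{R:RR0}(2) there is a projection $g\in I_e$ that commutes with $D_k$ and satisfies $gb\approx_\eps b$. Put $D_{k+1}:=C^*(D_k,g)$. When all such requirements have been met, the units of the algebras $I_e\cap D_k$ form an increasing approximate unit for $I_e$. They are central in $D_k$, and so lie in $\Delta_k$.

For (3), let $e\in\Delta_k$ and apply Theorem \ref{T:tiling} to $eD_ke\subseteq eAe$. This gives a finite-dimensional $D'\supseteq eD_ke$ and a self-adjoint $d\in D'$ with $\|a-d\|_e<\eps$. Let $c:=f(d)$, where $f(t):=\max\{-1,\min\{t,1\}\}$. Since $f$ is $1$-Lipschitz and $f(a)=a$, we have $\|a-c\|_{2,\tau}\le\|a-d\|_{2,\tau}$ for every $\tau\in T(eAe)$. Put $D_{k+1}:=D_k+\spn D_kD'D_k$.
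\end{proof}

We fix $D_k$, $\Delta_k$, $C$ and $\E$ from now on. By Proposition \ref{P:C}(1), the map $I\mapsto I\cap C$ is an isomorphism between the ideal lattices of $A$ and $C$, and $I\cap C$ generates $I$.

Proposition \ref{P:C}(3) concerns one corner at a time, and corners generating different ideals have quite different traces. The next lemma shows that one approximant can serve for all of them.

\begin{lemma}\label{L:dense}
Let $a\in A$ be a self-adjoint contraction, let $k\ge1$ and let $\eps>0$. There is a self-adjoint contraction $c\in C$ with $\|a-c\|_e<\eps$ for all $e\in\E\cap\Delta_k$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:seminorm}(1) it suffices to consider the minimal projections $e_1,\dots,e_m$ of $\Delta_k$. Write $I_j:=I_{e_j}$. Fix $\tau_j\in T(e_jAe_j)$, and let $(\pi_j,H_j,\xi_j)$ be the GNS representation of the state $x\mapsto\tau_j(e_jxe_j)$ of $A$. It is non-degenerate on $I_j$.

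Let $T:H_j\to H_i$ be a bounded operator that intertwines $\pi_j|_C$ and $\pi_i|_C$. We claim that it intertwines $\pi_j$ and $\pi_i$. Let $e\in\E\cap I_i\cap I_j$, and let $x\in eAe$ be a self-adjoint contraction. Choose contractions $c_n\in eCe$ with $\|x-c_n\|_e\to0$. For $b\in A$, Lemma \ref{L:seminorm}(2) gives
\[\|\pi_j(x-c_n)\pi_j(b)\xi_j\|\le\|(x-c_n)ebe_j\|_{e_j}\to0.\]
So $\pi_j(c_n)\to\pi_j(x)$ strongly, and likewise for $\pi_i$. Hence $T$ intertwines the two actions of $eAe$.

Now let $(g_n)$ and $(g_n')$ be increasing approximate units in $\E$ for $I_i$ and $I_j$. The projections $g_ng_n'$ form an approximate unit for $I_i\cap I_j$, so $T$ intertwines the two actions of $I_i\cap I_j$. For $x\in A$ it follows that
\[\pi_i(g_n)\pi_i(x)T\pi_j(g_n')=\pi_i(g_nxg_n')T=T\pi_j(g_nxg_n')=\pi_i(g_n)T\pi_j(x)\pi_j(g_n').\]
Letting $n\to\infty$ proves the claim.

Thus $C$ and $A$ generate the same von Neumann algebra in $\bigoplus_j\pi_j$. By Kaplansky's density theorem, the function
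\[\varphi(c,\tau_1,\dots,\tau_m):=\sum_j\tau_j(e_j(a-c)^2e_j)\]
has infimum zero over the self-adjoint contractions $c\in C$, for each choice of the $\tau_j$. This function is convex in $c$, and it is affine and continuous on the compact convex set $\prod_jT(e_jAe_j)$. The minimax theorem now gives $\inf_c\sup_{(\tau_j)}\varphi=0$.
\end{proof}

\begin{defn}
Let $L$ be the set of those $x=(x_n)\in A_\infty$ for which $\|x_n\|_e\to0$ for every $e\in\E$. Put
\[J_A:=L\cap L^*,\qquad E_A:=A+J_A,\qquad J_C:=J_A\cap C_\infty,\qquad E_C:=E_A\cap C_\infty.\]
\end{defn}

When $A$ is simple, $J_A$ is the usual trace-kernel ideal. In general it is not an ideal of $A_\infty$, but it has the following properties.

\begin{prop}\label{P:J}
Let $B$ be either $A$ or $C$.
\begin{enumerate}
\item The algebra $J_B$ has real rank zero, and there is an exact sequence of $C^*$-algebras
\[0\longrightarrow J_B\longrightarrow E_B\longrightarrow A\longrightarrow0.\]
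We write the quotient map as $x\mapsto\dot x$. We have $B\subseteq E_B$ and $\dot b=b$ for $b\in B$, and the sequence for $C$ is the restriction of that for $A$.
\item Let $e\in\E$, let $p\in eJ_Be$ be a projection, let $\mathcal Z\subset J_B$ be finite and let $\eta>0$. There is $y\in eJ_Be$ with $y^*y=p$ and $\|zy\|<\eta$ for all $z\in\mathcal Z$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The set $L$ is a closed left ideal of $A_\infty$. So $J_B$ is a hereditary subalgebra of $B_\infty$, and has real rank zero.

Let $a\in A$ and $e\in\E$. By Proposition \ref{P:C}(2), $ae$ is a limit of elements $e'ae$ with $e'\in\E\cap I_e$. Lemma \ref{L:seminorm}(2) then shows that $LA\subseteq L$. Hence $AJ_A+J_AA\subseteq J_A$, and $E_A$ is a $C^*$-algebra containing $J_A$ as an ideal. The ideal $A\cap J_A$ of $A$ is zero, for otherwise it would contain some $e\in\E$, whereas $\|e\|_e=1$. This gives the sequence for $A$.

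If $a\in A$ is a self-adjoint contraction, Lemma \ref{L:dense} provides $c\in C_\infty$ with $a-c\in J_A$. So $E_C$ maps onto $A$.

(2) Choose a projection $r\in eJ_Be$ with $r\ge p$ and $\|z(e-r)\|<\eta$ for $z\in\mathcal Z$. It suffices to find a partial isometry $v\in eJ_Be$ with $v^*v\ge r$ and $v^2=0$. For then $rv=0$, and $y:=vp$ is as required.

Represent $r$ by a sequence $(r_n)$. Fix $k$ with $e\in\Delta_k$, and write $e$ as a sum of minimal projections $e_j$ of $\Delta_k$. Choose projections $s_j\in e_jJ_Be_j$ with $\|r(e-\sum_js_j)\|<1/k$, and represent them by projections $s_{j,n}\in e_jBe_j$.

We have $\|s_{j,n}\|_{e_j}\to0$. By Lemma \ref{L:type}(2) and Proposition \ref{P:C}(1), for large $n$ there are therefore partial isometries $v_{j,n}\in e_jBe_j$ with initial projection $s_{j,n}$ and final projection orthogonal to $s_{j,n}$. Both $\|v_{j,n}\|_{e_j}$ and $\|v_{j,n}^*\|_{e_j}$ equal $\|s_{j,n}\|_{e_j}$. By Lemma \ref{L:seminorm}(1), for all large $n$ the partial isometry $v_n^{(k)}:=\sum_jv_{j,n}\in eBe$ satisfies
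\[(v_n^{(k)})^2=0,\qquad\|r_n(e-v_n^{(k)*}v_n^{(k)})\|<1/k,\qquad\|v_n^{(k)}\|_f+\|v_n^{(k)*}\|_f<1/k\]
for all $f\in\E\cap\Delta_k$. If $k(n)$ tends to infinity slowly enough, then $v:=(v_n^{(k(n))})_n$ has the required properties.
\end{proof}

\section{The characterisation of AF algebras}\label{S:Main}

We keep the notation of \S\ref{S:Dense}, and we assume in addition that every ideal of $A$ satisfies the UCT.

Let $H:=\C\Omega\oplus H_+$ be the full Fock space of $\ell^2(\N)$, where $\Omega$ is the vacuum vector. Let $P_0$ and $P_+$ be the projections onto the two summands, and write $\K:=\K(H)$. For $x\in E_A$ and $y\in E_A\otimes\B(H_+)$ we put $x\oplus y:=x\otimes P_0+y\in E_A\otimes\B(H)$.

We begin with a stable form of the main theorem. This is the only place where the UCT is used.

\begin{prop}\label{P:stable}
There are unital $*$-homomorphisms $\rho:A\to C\otimes\B(H)$ and $\pi:A\to C\otimes\B(H_+)$ with the following properties.
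\begin{enumerate}
\item $\rho(a)-(0\oplus\pi(a))\in C\otimes\K$ for all $a\in A$.
\item $\pi(I)\subseteq I\otimes\B(H_+)$ for every ideal $I$ of $A$.
\item For every finite $F\subset A$ and $\eps>0$ there is a unitary $W\in1+A\otimes\K$ with $W(a\oplus\pi(a))W^*\approx_\eps\rho(a)$ for all $a\in F$.
\end{enumerate}
\end{prop}

\begin{proof}
The isomorphism of ideal lattices identifies the primitive ideal spaces of $C$ and $A$ with a space $X$, and the inclusion $\iota:C\to A$ is $X$-full. For each ideal $I$ of $A$ the inclusion $I\cap C\to I$ induces an isomorphism in $K$-theory, by Proposition \ref{P:C}(1) and Lemma \ref{L:type}(1). It is therefore a $KK$-equivalence.

By Theorem \ref{T:quoted}, $\iota\otimes\id:C\otimes\Oinf\to A\otimes\Oinf$ is asymptotically unitarily equivalent to an isomorphism $\Psi$. Put $\Phi(a):=\Psi^{-1}(a\otimes1)\in C\otimes\Oinf$. Then there are unitaries $u_n\in A\otimes\Oinf$ with $u_n(a\otimes1)u_n^*\to\Phi(a)$ for all $a\in A$. In particular $\Phi(I)\subseteq I\otimes\Oinf$ for every ideal $I$.

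Following \cite{Pi97}, let $\lambda_0$ be the representation of $\Oinf$ on $H$ by the left creation operators, and let $\lambda_1$ be the unital representation on $H_+$ given by their restrictions to $H_+$. The difference $\lambda_0(x)-(0\oplus\lambda_1(x))$ has rank one when $x$ is a generator, and so it is compact for all $x$. We write $\lambda_i$ also for $\id_A\otimes\lambda_i$.

Put $\rho:=\lambda_0\Phi$ and $\pi:=\lambda_1\Phi$. Then (1) and (2) hold. For (3) take
\[W:=\lambda_0(u_n)\,(1\oplus\lambda_1(u_n))^*\in1+A\otimes\K\]
with $n$ large. Conjugation by the second factor takes $a\oplus\pi(a)$ close to $a\otimes1_H$, and conjugation by the first takes $a\otimes1_H$ close to $\rho(a)$.
\end{proof}

It remains to remove the summand $\pi$. We do so by finding copies of its finite pieces in the kernels $J_B$. Call a completely positive map $\theta:A\to M_n(C)$ {\bf ideal-preserving} if $\theta(I)\subseteq M_n(I)$ for every ideal $I$ of $A$. By Proposition \ref{P:stable}(2), the compression of $\pi$ to any finite-dimensional subspace of $H_+$ is ideal-preserving. The next lemma breaks such a map into pieces, each of which is carried by a single pure state.

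\begin{lemma}\label{L:pieces}
Let $\theta:A\to M_n(C)$ be ideal-preserving, let $F\subset A$ be finite and let $\delta>0$. There are an index $k$ and, for each $l$ in a finite set, the following data:
\begin{itemize}
\item a projection $e_l\in\E\cap\Delta_k$, and rows $w_{li}\in M_{1,n}(D_k)$ for $1\le i\le r_l$, with $w_{li}w_{l'j}^*=\delta_{ll'}\delta_{ij}e_l$;
\item elements $z_{lsi}\in Ae_l$ and scalars $\alpha_{lsij}(a)$, for $1\le s\le N_l$, $1\le i,j\le r_l$ and $a\in F$.
\end{itemize}
For all $a\in F$ they satisfy
\[\|z_{lsi}^*az_{lsj}-\alpha_{lsij}(a)e_l\|<\frac{\delta}{N_lr_l}\qquad\text{and}\qquad\theta(a)\approx_\delta\sum_{l,s,i,j}\alpha_{lsij}(a)\,w_{li}^*w_{lj}.\]
\end{lemma}

\begin{proof}
Choose $k_0$ such that $\theta(F)$ is within $\delta/3$ of $M_n(D_{k_0})$. For each simple summand $\mu$ of $D_{k_0}$ choose a minimal projection $e_\mu\in\Delta_{k_0}$ in it. Choose rows $w_{\mu i}$ over $D_{k_0}$ with $w_{\mu i}w_{\mu j}^*=\delta_{ij}e_\mu$, such that the $w_{\mu i}^*w_{\mu j}$ form a system of matrix units for $M_n(D_{k_0})$. For $a\in F$ there are then scalar matrices $\beta_\mu(a)$ with
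\[\theta(a)\approx_{\delta/3}\sum_{\mu,i,j}\beta_\mu(a)_{ij}w_{\mu i}^*w_{\mu j}.\]

Fix $\mu$, and let $r$ be the size of $\beta_\mu(a)$. Let $Q$ be a primitive ideal of $A$ with $e_\mu\notin Q$. Choose an irreducible representation $\sigma$ with kernel $Q$, and a vector state $\phi$ of $\sigma$ with $\phi(e_\mu)=1$. The completely positive map
\[\theta_Q:A\to M_r(\C),\qquad\theta_Q(a):=[\phi(w_{\mu i}\theta(a)w_{\mu j}^*)]_{ij},\]
vanishes on $Q$, and $\theta_Q(a)\approx_{\delta/3}\beta_\mu(a)$ for $a\in F$.

This map corresponds to a positive functional on $M_r(A/Q)$. That functional is a weak$^*$ limit of sums of vector functionals of the faithful representation $\id\otimes\sigma$. Hence there are $N$ and elements $x_{si}\in A$, for $s\le N$ and $i\le r$, such that
\[\beta_\mu(a)\approx_{2\delta/3}\sum_s[\phi(x_{si}^*ax_{sj})]_{ij}\qquad(a\in F).\]
By Remarks \ref{R:RR0}(3) there is a projection $p_Q\notin Q$ that excises $\phi$ on the elements $x_{si}^*ax_{sj}$ to within $\delta/(Nr)$.

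Every primitive ideal containing all of the $p_Q$ contains $e_\mu$. So $e_\mu$ lies in the ideal that they generate, and $[e_\mu]$ is dominated by a finite sum of classes $[p_Q]$. By Riesz decomposition and Proposition \ref{P:C}(1), if $k$ is large then each minimal projection $e_l$ of $\Delta_k$ under $e_\mu$ is subequivalent to some $p_Q$. Choose $v_l\in A$ with $v_l^*v_l=e_l$ and $v_lv_l^*\le p_Q$. Using the data belonging to this $Q$, put
\[r_l:=r,\quad N_l:=N,\quad w_{li}:=e_lw_{\mu i},\quad z_{lsi}:=x_{si}v_l,\quad\alpha_{lsij}(a):=\phi(x_{si}^*ax_{sj}).\]
We do this for every $\mu$, with a common $k$. The first estimate holds by the choice of $p_Q$. The second holds because, for distinct $l$, the systems of matrix units $(w_{li}^*w_{lj})_{ij}$ are orthogonal, and they add up to the original systems.
\end{proof}

\begin{lemma}\label{L:row}
Let $B$ be $A$ or $C$, and let $\theta:A\to M_n(C)$ be ideal-preserving. Let $\mathcal G\subset E_B$ and $\mathcal Z\subset J_B$ be finite, let $h\in J_B$ be a positive contraction, and let $\delta>0$. There is a row $R\in M_{1,n}(J_B)$ such that
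\[R^*xR\approx_{4\delta}h\,\theta(\dot x)\,h\quad(x\in\mathcal G),\qquad\|zR\|<\delta\quad(z\in\mathcal Z).\]
\end{lemma}

\begin{proof}
Apply Lemma \ref{L:pieces} with $F:=\{\dot x\;|\;x\in\mathcal G\}$, and lift each $z_{lsi}$ to an element $\tilde z_{lsi}\in E_Be_l$. By Remarks \ref{R:RR0}(2) there is a projection $t\in J_B$ that commutes with $D_k$ and satisfies $\|(ht-h)\theta(\dot x)\|<\delta$ for $x\in\mathcal G$.

Let $\eta>0$. We order the pairs $(l,s)$ and use Proposition \ref{P:J}(2) to choose, one after another, elements $y_{ls}\in e_lJ_Be_l$ with $y_{ls}^*y_{ls}=te_l$. We can arrange the following for all $x\in\mathcal G$, $z\in\mathcal Z$ and all $i,j$:
\begin{enumerate}
\item[(a)] $\|y_{ls}^*\tilde z_{lsi}^*x\tilde z_{lsj}y_{ls}-\alpha_{lsij}(\dot x)te_l\|<\delta/(N_lr_l)$;
\item[(b)] $\|y_{ls}^*\tilde z_{lsi}^*x\tilde z_{l's'j}y_{l's'}\|<\eta$ whenever $(l,s)\ne(l',s')$;
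\item[(c)] $\|z\tilde z_{lsi}y_{ls}\|<\eta$.
\end{enumerate}
For (a), note that $\tilde z_{lsi}^*x\tilde z_{lsj}-\alpha_{lsij}(\dot x)e_l$ is at distance less than $\delta/(N_lr_l)$ from some element of $J_B$, and we make $y_{ls}$ almost annihilate that element. Conditions (b) and (c) also ask only that the element being chosen should almost annihilate finitely many elements of $J_B$ that are already known.

Put $R_0:=\sum_{l,s,i}\tilde z_{lsi}y_{ls}w_{li}$ and expand $R_0^*xR_0$. If $\eta$ is small then by (b) the terms with $(l,s)\ne(l',s')$ have a sum of norm less than $\delta$. By (a), the other terms have a sum within $\delta$ of $t\sum\alpha_{lsij}(\dot x)w_{li}^*w_{lj}$. Indeed, the error for each $l$ is an $r_l\times r_l$ matrix with entries of norm less than $\delta/r_l$, and the errors for distinct $l$ are orthogonal.

Therefore $R_0^*xR_0\approx_{3\delta}t\,\theta(\dot x)$, and $R:=R_0h$ satisfies the first estimate. By (c) it satisfies the second when $\eta$ is small.
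\end{proof}

We can now move any finite subset of $J_B\otimes\K$ into the first corner without disturbing the representation $x\mapsto x\oplus\pi(\dot x)$.

\begin{prop}\label{P:fold}
Let $B$ be $A$ or $C$, let $\mathcal X\subset E_B$ and $\mathcal Y\subset J_B\otimes\K$ be finite, and let $\eps>0$. There is a unitary $V\in1+J_B\otimes\K$ such that
\[\|[V,x\oplus\pi(\dot x)]\|<\eps\quad(x\in\mathcal X),\qquad\operatorname{dist}(VyV^*,J_B\otimes P_0)<\eps\quad(y\in\mathcal Y).\]
\end{prop}

\begin{proof}
We may assume that $\mathcal X$ and $\mathcal Y$ are self-adjoint sets of contractions, and that the elements of $\mathcal Y$ are finite matrices over $J_B$. Let $0<\delta<1$.

Since $\pi(A)\subseteq E_B\otimes\B(H_+)$, we can use quasicentral approximate units to choose positive contractions $h\in J_B$ and $g\in\K(H_+)$, with $g$ of finite rank, such that $b:=h\otimes g$ satisfies
\[\|[b,\pi(\dot x)]\|<\delta\quad(x\in\mathcal X),\qquad\|(P_+-b^2)y\|<\delta\quad(y\in\mathcal Y).\]
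Let $\theta$ be the compression of $\pi$ to the range of $g$. Apply Lemma \ref{L:row} to $\theta$ and $h$, with $\mathcal G:=\{1\}\cup\mathcal X\cup\mathcal X^*\mathcal X$, with $\mathcal Z$ the set of entries of elements of $\mathcal Y$, and with a sufficiently small tolerance. We regard $S:=Rg$ as an element of $P_0(J_B\otimes\K)P_+$. Then
\[S^*(x\otimes P_0)S\approx_\delta b\,\pi(\dot x)\,b\quad(x\in\mathcal G),\qquad\|S^*y\|<\delta\quad(y\in\mathcal Y).\]

Let $x\in\mathcal X$ and put $Z:=(x\otimes P_0)S-S\pi(\dot x)$. Expanding $Z^*Z$ into four terms, we find that it is within $4\delta$ of $[\pi(\dot x),b]^*[\pi(\dot x),b]$. Hence $\|Z\|^2<5\delta$. Since $\mathcal X$ is self-adjoint, the skew-adjoint element $T:=S-S^*$ commutes with $x\oplus\pi(\dot x)$ to within $2\sqrt{5\delta}$. So the unitary
\[V:=\exp(\vartheta T)\in1+J_B\otimes\K,\]
where $\vartheta$ is the least positive zero of the cosine, satisfies the first estimate when $\delta$ is small.

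Now let $y\in\mathcal Y$. We have $TP_0y=-S^*y$, so $\|(V-1)P_0y\|\le\vartheta\delta$. On the other hand
\[P_+VP_+=\cos\big(\vartheta(S^*S)^{1/2}\big),\qquad\|(P_+-S^*S)y\|<2\delta,\qquad\|S^*S\|\le2,\]
where the functional calculus is taken in the corner $P_+$. The function $\cos(\vartheta\sqrt t)$ is Lipschitz on $[0,2]$ and vanishes at $t=1$. Hence $\|P_+VP_+y\|$ is at most a universal constant times $\delta$, and the same is then true of $\|P_+Vy\|$. Applying this to both $y$ and $y^*$, we see that $VyV^*$ is within $\eps$ of $P_0VyV^*P_0\in J_B\otimes P_0$ when $\delta$ is small.
\end{proof}

We are ready to prove the main theorem. Proposition \ref{P:fold} is used twice: once in $C_\infty$ to construct the approximating elements, and once in $A_\infty$ to construct the conjugating unitary.

\begin{thrm}\label{T:Main}
A separable $C^*$-algebra $A$ is AF if and only if the following conditions hold:
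\begin{enumerate}\renewcommand{\labelenumi}{(\roman{enumi})}
\item $A$ is nuclear and every ideal of $A$ satisfies the UCT;
\item $A$ has real rank zero and stable rank one;
\item $K_1(A)=0$ and $K_0(A)$ is unperforated.
\end{enumerate}
\end{thrm}

\begin{proof}
It is well known that AF algebras have these properties. For the converse, it suffices by Bratteli's criterion \cite{Br72} to approximate each finite subset of $A$ by a finite-dimensional subalgebra.

The algebra $A$ has an approximate unit of projections. The corresponding corners are of AF type by Lemma \ref{L:type}(1), and their ideals are stably isomorphic to ideals of $A$. So we may assume that $A$ is unital and non-zero, and use the notation above.

Let $F\subset A$ be a finite set of contractions and let $0<\eps<1/2$. Take $W$ as in Proposition \ref{P:stable}(3). Since $K_1(A)=0$, the unitary $W$ is connected to $1$ in the unitisation of $A\otimes\K$. It therefore lifts to a unitary $\widetilde W\in1+E_C\otimes\K$. For $a\in F$ choose a lift $x_a\in E_C$ of $a$.

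Recall that $\rho$ and $\pi$ take values in $C\otimes\B(H)\subseteq E_C\otimes\B(H)$. By Proposition \ref{P:stable}(1), the element $\widetilde W^*\rho(a)\widetilde W-(x_a\oplus\pi(a))$ lies in $E_C\otimes\K$. Its image in $A\otimes\K$ has norm less than $\eps$. So there is $j_a\in J_C\otimes\K$ with
\[\widetilde W^*\rho(a)\widetilde W\approx_\eps(x_a\oplus\pi(a))+j_a.\]
Apply Proposition \ref{P:fold} with $B=C$ to the elements $x_a$ and $j_a$. We obtain a unitary $V\in1+J_C\otimes\K$ and elements $c_a\in x_a+J_C\subseteq C_\infty$ with
\[V\widetilde W^*\rho(a)\widetilde WV^*\approx_{3\eps}c_a\oplus\pi(a).\]
The unitary $U:=V\widetilde W^*W$ lies in $1+J_A\otimes\K$, because $\widetilde W$ and $W$ have the same image over $A$. It satisfies
\[U(a\oplus\pi(a))U^*\approx_{4\eps}c_a\oplus\pi(a)\qquad(a\in F).\]

Now apply Proposition \ref{P:fold} with $B=A$, $\mathcal X=\{a,c_a\;|\;a\in F\}$ and $\mathcal Y=\{U-1\}$, noting that $\dot c_a=a$. If $V'$ is the resulting unitary and $U':=V'UV'^*$, then
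\[U'(a\oplus\pi(a))U'^*\approx_{6\eps}c_a\oplus\pi(a)\qquad\text{and}\qquad U'\approx_\eps w\oplus1\]
for some $w\in A_\infty$. The element $w$ is invertible, and is within $\eps$ of the unitary $u$ in its polar decomposition. Thus $U'\approx_{2\eps}u\oplus1$, and compressing by $P_0$ gives
\[uau^*\approx_{10\eps}c_a\in C_\infty\qquad(a\in F).\]
Represent $u$ by a sequence of unitaries $u_n\in A$. For large $n$, and then large $k$, every element of $F$ is within $11\eps$ of the finite-dimensional subalgebra $u_n^*D_ku_n$.
\end{proof}

\section{Applications and Examples}\label{S:Applications}

We first return to higher rank graphs, for which condition (i) of Theorem \ref{T:Main} follows from condition (ii). We refer to \cite{KP00} for the definitions.

\begin{thrm}\label{T:kgraph}
Let $\Lambda$ be a row-finite $k$-graph with no sources. Then $C^*(\Lambda)$ is AF if and only if it has real rank zero and stable rank one, $K_1(C^*(\Lambda))=0$, and $K_0(C^*(\Lambda))$ is unperforated. The same criterion holds for every crossed product of an AF algebra by $\Z^k$.
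\end{thrm}

\begin{proof}
Let $A$ be one of these algebras. It carries an action $\gamma$ of $\T^k$ for which $A\rtimes_\gamma\T^k$ is AF: in the first case the gauge action \cite[\S5]{KP00}, and in the second the dual action.

Suppose that $A$ has real rank zero, and let $I$ be an ideal. If $p\in I$ is a projection then $\gamma_z(p)$ is homotopic to $p$, and so lies in $I$. As $I$ is generated by its projections, it is $\gamma$-invariant. Thus $I\rtimes_\gamma\T^k$ is an ideal of an AF algebra, and is AF. By Takai duality $I$ is stably isomorphic to a crossed product of this AF algebra by $\Z^k$. Hence $I$ is nuclear and satisfies the UCT \cite{RS87}, and Theorem \ref{T:Main} applies.
\end{proof}

After tensoring with the universal UHF algebra $\Q$, the conditions on stable rank and on the order of $K_0$ can be exchanged for finiteness.

\begin{cor}\label{C:rational}
Let $A$ be a separable nuclear $C^*$-algebra of real rank zero whose ideals satisfy the UCT. Then $A\otimes\Q$ is AF if and only if every quotient of $A$ is stably finite and has torsion $K_1$-group. In that case $A$ embeds in an AF algebra.
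\end{cor}

\begin{proof}
The conditions are clearly necessary. If they hold, then $A':=A\otimes\Q$ is nuclear and has real rank zero, its ideals satisfy the UCT, and its quotients are stably finite with trivial $K_1$. Multiplication by any positive integer is a bijection of $V(A')$, so $K_0(A')$ is unperforated. It remains to show that $V(A')$ is cancellative.

Suppose that $a+c=b+c$ in $V(A')$. In the quotient by the ideal generated by $a$ we have $c=b+c$, so $b$ vanishes there. By symmetry, $a$ and $b$ generate the same ideal $I$. Since $K_1(A'/I)=0$, the map $K_0(I)\to K_0(A')$ is injective, and so we may take $c\in V(I)$.

Choose $m$ with $c\le ma$ and $c\le mb$. Then $ma+a=ma+b$ and $mb+a=mb+b$. Repeated use of these relations gives $2ma=ma+mb=2mb$, and hence $a=b$.
\end{proof}

When $k=2$ the conditions on $K_1$ can be read from the vertex matrices $M_1$ and $M_2$. Following \cite{Ev08}, put
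\[\partial_1:=(1-M_1^t,\;1-M_2^t):\Z\Lambda^0\oplus\Z\Lambda^0\to\Z\Lambda^0,\]
\[\partial_2:=\binom{M_2^t-1}{1-M_1^t}:\Z\Lambda^0\to\Z\Lambda^0\oplus\Z\Lambda^0,\]
and write $H_1(\Lambda):=\ker\partial_1/\im\partial_2$. For a saturated hereditary set $S\subsetneq\Lambda^0$, let $\Lambda\setminus S$ be the $2$-graph obtained by deleting the vertices in $S$.

\begin{cor}
Let $\Lambda$ be a row-finite $2$-graph with no sources, and suppose that $C^*(\Lambda)$ has real rank zero.
\begin{enumerate}
\item $C^*(\Lambda)$ is AF if and only if it has stable rank one, its $K_0$-group is unperforated, and $H_1(\Lambda)=0$.
\item $C^*(\Lambda)\otimes\Q$ is AF if and only if, for every saturated hereditary $S\subsetneq\Lambda^0$, the algebra $C^*(\Lambda\setminus S)$ is stably finite and $H_1(\Lambda\setminus S)$ is a torsion group.
\end{enumerate}
\end{cor}

\begin{proof}
By \cite{Ev08} we have $K_1(C^*(\Lambda))\cong H_1(\Lambda)$, so (1) follows from Theorem \ref{T:kgraph}. The proof of that theorem shows that all ideals of $C^*(\Lambda)$ are gauge-invariant and satisfy the UCT. The non-zero quotients are therefore the algebras $C^*(\Lambda\setminus S)$ \cite[Theorem 5.2]{RSY03}, and (2) follows from Corollary \ref{C:rational}.
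\end{proof}

We note two further consequences whose statements do not involve the UCT. The first requires no condition on dimension growth.

\begin{cor}
Let $A$ be a separable $C^*$-algebra of real rank zero.
\begin{enumerate}
\item Suppose that $A$ is an inductive limit of a sequence of separable type {\rm I} algebras. Then $A$ is AF if and only if it has stable rank one, $K_1(A)=0$ and $K_0(A)$ is unperforated.
\item If $A$ is nuclear and homotopy equivalent to an AF algebra, then $A$ is AF.
\end{enumerate}
\end{cor}

\begin{proof}
In (1), every ideal of $A$ is again such an inductive limit, so it is nuclear and satisfies the UCT.

In (2), a homotopy equivalence with an AF algebra $A'$ gives $K_1(A)=0$ and $V(A)\cong V(A')$. So $A$ is of AF type, and the ideals of $A$ correspond to those of $A'$. A homotopy starting at the identity map moves each projection through equivalent projections, and therefore preserves every ideal of $A$ or of $A'$. Hence corresponding ideals are homotopy equivalent, and the ideals of $A$ satisfy the UCT. In both cases Theorem \ref{T:Main} applies.
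\end{proof}

\begin{exs}
None of the four conditions in parts (ii) and (iii) of Theorem \ref{T:Main} can be omitted, since each of the following algebras fails exactly one of them.
\begin{enumerate}
\item The Jiang--Su algebra does not have real rank zero.
\item The Cuntz algebra $\mathcal O_2$, which is the algebra of a $1$-graph, does not have stable rank one.
\item A Bunce--Deddens algebra has $K_1\cong\Z$. Such algebras are stably isomorphic to algebras of $2$-graphs \cite{PRRS06}.
\item A simple AH algebra of real rank zero and bounded dimension, with $K_1=0$ and with torsion in $K_0$ (see \cite{EG96}), does not have unperforated $K_0$-group.
\end{enumerate}
Moreover, Dadarlat \cite{Da00} constructed non-nuclear subalgebras of AF algebras that satisfy (ii) and (iii).
\end{exs}

\begin{rem}
We do not know whether the UCT hypothesis in Theorem \ref{T:Main} is redundant. We also point out that Theorem \ref{T:kgraph} is a criterion in terms of invariants of $C^*(\Lambda)$. It shows that real rank, stable rank and ordered $K$-theory give the only obstructions to being AF, but it does not translate all of these into combinatorial conditions on $\Lambda$.
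\end{rem}

\end{document}
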